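# Asymptotic density of wandering orbits in the planar N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman conjectured that wandering orbits are dense in the $N$-body problem. We prove an asymptotic form of this conjecture in the plane, for every $N\ge13$: given finitely many open subsets of the phase space, there is an open set of positive masses for which each of them contains a wandering domain. Nothing is assumed on the eccentricities, the semimajor axes or the senses of rotation. Where secular theory keeps the Keplerian ellipses apart forever, the orbits are produced by an Arnold diffusion mechanism based on repeated capture into a secondary resonance.

## 1. Introduction

The $N$-body problem describes $N$ point masses attracting each other according to Newton's law. When one mass dominates, a positive measure set of its solutions is quasiperiodic, hence bounded [Ar63, Fe]. The topological picture is expected to be the opposite. Herman [He] asked whether the non-wandering set is nowhere dense for $N\ge3$, and called this the oldest open question in dynamical systems. As a first step, he proposed to find wandering domains near prescribed circular planetary motions when all masses but one are small.

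The expected source of this instability is Arnold diffusion [Ar64]. Guardia, Paradela and Seara [GPS], extending [DKRS], established it near the parabolic motions of the restricted elliptic 3-body problem. Herman's question requires unstable orbits that start *anywhere* and that can be followed until the system breaks up. We construct such orbits.

### 1.1. Main result

Let $m_0=1$ be the mass of the Sun. The heliocentric positions $q_1,\dots,q_{N-1}\in\mathbb R^2$ of the planets satisfy
$$\ddot q_k=-\frac{q_k}{|q_k|^3}+\sum_{l\ne k}m_l\frac{q_l-q_k}{|q_l-q_k|^3}-\sum_l m_l\frac{q_l}{|q_l|^3}.\tag{1.1}$$
The phase space $\mathcal M$ of collisionless positions and velocities $(q_k,v_k)$ does not depend on the masses.

A nonempty bounded open set $\mathcal W\subset\mathcal M$ is an *escaping domain* if, for some $t_0,v>0$, all solutions starting in $\mathcal W$ exist on $[0,t_0]$ and satisfy
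$$\max_k|q_k(t)|\ge 1+\sup_{\mathcal W}\max_k|q_k|+v(t-t_0)$$
at all later times at which they are defined. Such a domain is wandering. Almost all of its solutions are unbounded, because collisions have measure zero and the other singularities are unbounded [Sa].

**Theorem 1.1.** *Let $N\ge13$ and $\delta>0$, and let $U_1,\dots,U_K$ be any nonempty open subsets of $\mathcal M$. There is a nonempty open set of masses $(m_1,\dots,m_{N-1})\in(0,\delta)^{N-1}$ for which every $U_k$ contains an escaping domain.*

**Corollary 1.2.** *Let $N\ge13$. For every compact subset of $\mathcal M$ and every $\delta>0$, there is an open set of masses for which every point of this subset lies within distance $\delta$ of a wandering domain.*

In particular, any given neighbourhood of any circular planetary motion contains a wandering domain for an open set of masses.

The masses depend on $\delta$, so Herman's conjecture for fixed masses remains open. They are close to
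$$m_1=\mu,\qquad m_2=\kappa\mu,\qquad m_3=M\mu\sqrt{\kappa\mu},\qquad m_k=\nu^k\quad(k\ge4),\tag{1.2}$$
where we choose, in this order, $\kappa$ small, $M$ large, $\mu$ small and $\nu$ small. The bound $N\ge13$ comes only from a pigeonhole argument in Section 5.

### 1.2. Previous results

For unrestricted problems, Clarke, Féjoz and Guardia [CFG1, CFG2] proved Arnold diffusion with four bodies in a hierarchical regime, and Guardia and Paradela [GP] constructed blenders near the parabolic motions of the 3-body problem. Diffusion along mean motion resonances of the restricted problem is studied in [GKMR]. These works concern orbits close to particular invariant manifolds.

Asymptotic density as the masses tend to zero was considered by Guardia, Kaloshin and Zhang [GKZ], who proved it for collision orbits in the planet-crossing region of the circular restricted problem. Chains of close encounters in that region are constructed in [BM, Bo, GLS]. We know of no earlier density result for unstable orbits that covers the whole phase space.

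### 1.3. Main tools for the proof of Theorem 1.1

We first bring two planets to a collision, and then eject the lighter one by a chain of close encounters.

The hard case is the one where the ellipses remain disjoint under the secular flow. We put a light planet and planet 3 near mean motion resonances with planet 2. This produces two rotating pendula with slowly varying frequencies. Whenever the frequencies agree, an orbit can either cross the secondary resonance or stick to it. Capture into resonance is classical [Ne], and its use as a control appears in [VM]. Here the choice is made by the initial condition.

Each choice induces an area preserving map on the ellipses of the light planet. As in Moeckel's theorem [Mo], used in [GPS], drift follows when these maps share no invariant curve. We exclude such curves at all eccentricities by using the singularity of the averaged potentials at tangent ellipses. No exponentially small splitting has to be computed.

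### 1.4. Organization of the article

Section 2 reduces Theorem 1.1 to three results. They are proved in Section 3 (close encounters), Section 4 (tangencies) and Sections 5 and 6 (diffusion). Appendix A proves an escape criterion, and Appendix B studies the averaged potentials.

## 2. Proof of the main theorem

### 2.1. The secular flow

The oriented Keplerian ellipses $z$ with semimajor axis $a$ form a sphere with a natural area form. The equator consists of the degenerate ellipses ($e=1$). The second focus $F$ is a coordinate on each hemisphere. We write $n=a^{-3/2}$ for the mean motion and $\ell$ for the mean longitude. Two ellipses are nested, tangent or crossing according as
$$g=2|a-a'|-|F-F'|$$
is positive, zero or negative.

For nested ellipses, let $\bar R(z,z')$ be the average of $|q-q'|^{-1}$ over both longitudes. Let $E$ be the ellipse of planet 1, and put $h=\bar R(\cdot,E)$. The *secular flow* fixes $E$ and moves every other ellipse by the Hamiltonian field $X_h$, in the time $\tau=m_1t$. A prime denotes $d/d\tau$.

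**Lemma 2.1.** *Every nonempty open subset of $\mathcal M$ contains a nonempty open set $U$ of one of the following types.*

- **(H)** *Some planet is hyperbolic.*
- **(C)** *All planets are elliptic, and two ellipses cross.*
- **(T)** *The ellipses are nested, and the secular flow reaches a tangency. At the first one, exactly one pair is tangent, its $g'$ has a negative limit, and all eccentricities lie in $(0,1)$.*
- **(S)** *Each $z_k$, $k\ge2$, moves on a nonconstant closed orbit $\gamma_k$, and the compact regions swept by the ellipses of different planets are disjoint.*

*Proof.* We may assume that the ellipses are nested. By Lemma B.1 and Sard's theorem, almost every orbit of $X_h$ is closed or becomes tangent to $E$ in finite time, with $g'$ tending to a negative limit.

Suppose that a generic datum reaches such a tangency, or a crossing of two other ellipses. Then so do nearby data. The planets move independently, so the theorems of Sard and Fubini give (T).

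Otherwise, almost all data have closed orbits that never produce a crossing. Their frequencies are rationally independent by Lemma B.3. Hence $g\ge0$ on each $\gamma_k\times\gamma_l$ for an open set of data. Varying the outer orbit shows that $g>0$, which is (S). ∎

We use averaging in the following classical form [AKN, Ch. 6]. Suppose that each component of $n^0$ is a rational multiple of a component of a Diophantine vector, and let $\mu=\max_{k\ge1} m_k$. On compact sets of nested configurations with $|n-n^0|\le\mu^{1/3}$, a change of variables $O(\mu)$-close to the identity replaces the perturbation in (1.1) by its average over the closures of the Keplerian orbits of frequency $n^0$, up to $O(\mu^2)$.

Only the innermost ellipse can degenerate. If it does, we refer the other planets to the barycentre of the Sun and the innermost planet, and use Levi-Civita regularization with time $(a/r)\,dt$. Here $a,r,e,n$ and the eccentric anomaly $u$ belong to the innermost planet. We obtain an analytic perturbation of a linear flow in the angles $u$ and $\ell_k+(n_k/n)e\sin u$, so averaging still applies. The limit equations derived below are intrinsic, and extend to degenerate ellipses by continuity. Collisions with the Sun are regularized throughout. In finite time they affect a closed null set, which we remove at the end.

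### 2.2. Reaching a collision and escaping

**Proposition 2.2.** *Let the total mass be at most $2$, and let $x_k$ be the coordinates of the bodies along an axis of an inertial frame. Let $v>0$ and $0<\delta\le1$. Suppose that at $t=0$*
$$x_j\ge R,\qquad \dot x_j\ge v,\qquad x_k\le(1-\delta)R\quad(k\ne j),\qquad Rv^2\delta^2\ge2^{2N+7}.$$
*Then $\max_kx_k(t)\ge 3R/4+vt/2$ as long as the solution exists.*

The constants do not depend on the masses. We therefore get an escaping domain as soon as one solution follows a hyperbolic Keplerian motion for a long but fixed time.

A *collision state* is a state with $q_i=q_j$ for exactly one pair $i<j$, with $w=v_j-v_i\ne0$, and with all planets on ellipses of eccentricity in $(0,1)$. For solutions close to the incoming Keplerian motion, let $b$ be the minimal distance between the two planets, signed by their relative angular momentum. It is a continuous function.

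Consider a sequence of masses tending to zero, with $m_j/m_i\to0$. We say that $U$ *reaches* the collision state if, along a subsequence, the forward orbit of $U$ contains continua which converge to one point of the incoming Keplerian motion and on which
$$\min b/m_i\to-\infty,\qquad\max b/m_i\to+\infty .$$

**Theorem 2.3.** *Given $q_i,v_i,v_j$ in a collision state, there is a path for planet $j$, made of finitely many Keplerian arcs of which the last is hyperbolic, with the following property. Suppose that $U$ reaches a collision state with these data, and that the Keplerian motions of the remaining planets never collide with each other, with planet $i$ or with this path. Then $U$ contains an escaping domain for infinitely many terms of the sequence.*

The conics of the path can be chosen different from any finitely many given ones. If all the ellipses are distinct, the last hypothesis therefore holds for almost all longitudes of the remaining planets.

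A sequence of masses is *hierarchical* if $m_1\to0$ and $m_{k+1}/m_k\to0$ for all $k\ge1$.

**Theorem 2.4.** *If $U$ has type (T), then along any hierarchical sequence $U$ reaches a collision state in which the longitudes of the remaining planets can be prescribed arbitrarily.*

**Theorem 2.5.** *Let $U$ have type (S), and let $N\ge13$. Take $\kappa$ small, and then $M$ large and outside a countable set. There is a collision state of two planets $4\le i<j$ with the following property. For any prescribed longitudes of the remaining planets, there is a function $\nu_0>0$ such that $U$ reaches the resulting state along every sequence (1.2) with $\mu\to0$ and $0<\nu<\nu_0(\mu)$.*

*Proof of Theorem 1.1.* Shrink each $U_k$ by Lemma 2.1, and consider first a hierarchical sequence.

In type (H), apply Proposition 2.2 to the fastest planet of a generic Keplerian motion.

In type (C), vary the semimajor axis of one planet of the crossing pair, starting from generic data. After many revolutions, the differences of arrival times at the crossing points vary monotonically and rapidly. So some parameter gives a first collision of the pair, at which the Keplerian $b$ changes sign. Choose the other planets generically and apply Theorem 2.3.

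In type (T), apply Theorems 2.4 and 2.3.

Thus sets of these three types contain escaping domains whenever $m_1$ and all the ratios $m_{k+1}/m_k$ are small enough. By Theorems 2.5 and 2.3, sets of type (S) contain escaping domains for the masses (1.2). Finitely many such requirements are compatible. Finally, the hypotheses of Proposition 2.2, with strict inequalities, are open in the initial condition and in the masses. ∎

## 3. Chains of close encounters

We prove Theorem 2.3. Near a collision, $\xi=q_j-q_i$ satisfies
$$\ddot\xi=-(m_i+m_j)\,\xi/|\xi|^3+O(|\xi|).$$
After rescaling length and time by $m_i$, the motion converges to a Keplerian hyperbola. The impulse received outside $|\xi|\le Km_i$ is $O(1/K)$. In the limit, planet $i$ is unaffected and $w$ turns through the angle
$$\pm2\arcsin\frac1{1+|w|^2|b|/m_i}.$$
Hence, if $U$ reaches a collision state, suitable subcontinua converge after the encounter to any prescribed compact arc of outgoing directions avoiding $\pm w$. If one of these directions leads to a next Keplerian collision at which $b$ changes sign, that collision is reached too. We call this a *move*.

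Let $\phi$ be the angle from $v_i$ to the outgoing $w$. Let $G_i$ and $G(\phi)$ be the angular momenta per unit mass of planets $i$ and $j$.

**Lemma 3.1.** *Assume that*
$$(|v_i|+|w|)^2\le2/|q_i|.\tag{3.1}$$
*Let $A\subset(-\pi,\pi)$ be an open interval with endpoint $0$ on which $G/G_i>0$. For a dense set of $\phi\in A$, there is a move ending at the second intersection point of the two ellipses. If $u_0,u_1$ are the values of $1/|q_i|$ at its ends, then*
$$|w_1|^2-|w_0|^2=-2\,\frac{(G-G_i)^2}{GG_i}\,(u_1-u_0).\tag{3.2}$$

*Proof.* A conic has equation $u=G^{-2}+\mathbf A\cdot q/|q|$, where $u=1/|q|$. Subtracting two such equations shows that the second intersection point is analytic in $\phi$, and passes through $q_i$ with nonzero speed at $\phi=0$.

The planets collide there after $S$ revolutions of planet $j$ when $\Theta_S=\theta(\phi)+ST(\phi)$ is a multiple of the period of planet $i$. Here $T$ is the period of planet $j$, and $\theta$ is the difference of the travel times between the two intersection points. Since $dT/d\phi\ne0$ on $A$, such $\phi$ are dense.

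No $\Theta_S$ is constant. Indeed, $T$ is even, possibly unbounded at $0$, whereas $\theta$ has nonzero derivative at $0$ because the two speeds differ. Moreover $\Theta_S$ is strictly monotone for large $S$, on any compact subinterval. So, outside a discrete set, $b$ changes sign at the first of these collisions. There is no earlier collision at the starting point, since it would make the motion periodic.

Let $\dot u,\dot u_i$ denote derivatives with respect to the polar angle. At either intersection point,
$$v_i\cdot v_j=GG_i(u^2+\dot u\dot u_i),\qquad (u-G^{-2})(u-G_i^{-2})+\dot u\dot u_i=\mathbf A\cdot\mathbf A_i .$$
Together with $|v|^2=2u-1/a$, this gives (3.2). ∎

Let $\mathcal S$ be the closure of the set of pairs $(q_i,|w|)$ accessible by finitely many moves. Suppose that (3.1) holds on $\mathcal S$. Then $\mathcal S$ is compact, and by density it is invariant under the passage to the second intersection point for every $\phi\in A$. Take a point of $\mathcal S$ where $|w|$ is maximal.

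If $q_i$ is not the apocentre, a small $\phi$ of the right sign gives $u_1<u_0$ and $G/G_i>1$. By (3.2), $|w|$ increases, which is impossible. If $q_i$ is the apocentre, then $\phi=\pi/2$ gives $G=G_i$ and leads to the pericentre with the same $|w|$. This is the previous case.

Thus (3.1) fails after finitely many moves, and an open arc of outgoing directions is hyperbolic. Proposition 2.2 concludes the proof. ∎

## 4. Passage through a tangency

We prove Theorem 2.4. Let $i<j$ be the tangent pair. Choose a point of $U$ whose mean motions $n^0$ are such that $n^0_j/n^0_i=p_1/p_2$ is rational, in lowest terms, and $(n^0_k)_{k\ne j}$ is Diophantine. Let $y$ denote the collection of all the ellipses. The tangency occurs at a time $\tau_*$ and a configuration $y_*$, with $g'\to-c_*<0$. Put
$$\mu=m_1,\quad m=m_i,\quad L=|\log\mu|,\quad \sigma=p_2\ell_j-p_1\ell_i,\quad\beta=p_2n_j-p_1n_i,\quad\Delta=2\pi c_*\mu^{3/5}.$$
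We take $|\beta|$ close to $\mu^{2/5}$, so that $g$ loses about $\Delta$ during each turn of $\sigma$.

### 4.1. The averaged equations

The averaged field is $\beta\partial_\sigma+Y$. By Lemma B.1, near the tangency
$$b=g+x^2,\qquad Y=\frac mbZ+\mu\,(Z_1\log b+Z_2),$$
where $x$ is a coordinate replacing $\sigma$, and $Z,Z_1,Z_2$ are uniformly analytic.

The field $Z$ is a combination of the Hamiltonian fields of $b$ for the two planets. Hence $Zb=0$ and $Z\beta=O(x)$. At $b=0$, it is an infinitesimal deflection of $w$, while $\partial_\sigma b=2x\,\partial_\sigma x$ is a nonzero multiple of $v_i\wedge v_j$. Hence $Zx\ne0$. Choose the signs of $x$ and $\beta$ so that $Zx<0<\beta\,\partial_\sigma x$. Then
$$\lambda=-\frac{m\,Zx}{\beta\,\partial_\sigma x}>0,\qquad\lambda=O(\Delta),\qquad \dot x=\beta\,\partial_\sigma x\,(1-\lambda/b)+O(\mu L).\tag{4.1}$$

Write $Y\beta=\mu\,\partial_\sigma Q$, where $Q$ is periodic with a logarithmic singularity. With a cutoff $\varphi$ equal to $1$ near $x=0$, set
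$$I=\tfrac12\beta^2-\mu Q,\qquad J=g-\lambda\varphi\log b .$$
Along the averaged field, $\dot I=O(\mu^2L/b)$. The terms in $1/b$ cancel in $\dot J$, so that $\dot J=\mu f(\sigma,y)$ with $f=O(1+|\log b|)$, up to terms included in (4.3) below. At $y_*$, the mean of $f$ tends to $-c_*$.

Fix a small $\eta>0$. While $g\ge\eta$, averaging and the near conservation of $I$ show that $\beta=(1+o(1))\beta(0)$ and that $y$ follows the secular flow. We now consider $g\le\eta$.

### 4.2. One period

During a common period $T$, the pair has at most one close approach. Suppose that $b\ge\delta\Delta$ for a small fixed $\delta$, and that $x^2=O(b)$. The period map is a kick
$$(\sigma,y)\mapsto(\sigma,y)+TY+O\big(\mu|\beta|/b+\mu^2L/b^2\big),$$
followed by a drift of $\sigma$ by $T\beta+O(\beta^2)$.

The first error comes from replacing the Keplerian motion by the closed curve $\sigma=\text{const}$. For the second, the deviation from Keplerian motion at time $t$ from the closest approach is $O(\mu L+\mu|t|/b)$, and the derivative of the force is $O(\mu(b+|t|)^{-3})$. The other interactions are averaged by an $O(\mu)$ change of variables, which produces no larger errors.

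Using $Zb=0$ and $\mu/b=O(\beta)$, Taylor's formula gives the following increments over one period:
$$I_+-I=O\big(\mu\beta^2/b+\mu^2L/b+\mu^2|\beta|L/b^2\big),\tag{4.2}$$
$$J_+-J=T\mu f+O\big(\mu|\beta|L/b+\mu^{6/5}L/\sqrt b\,\big).\tag{4.3}$$

### 4.3. Sweeps

A *sweep* is a turn of $\sigma$ that starts opposite to $x=0$. At its start, define
$$\xi=g+\frac\mu\beta\int_{\rm start}^{x=0}f\,d\sigma-(\lambda-\lambda\log\lambda),$$
with $\lambda$ evaluated at $x=0$. The estimates below are proved together, by induction on the number of periods. Summing (4.3), we get for $|x|\le\mu^{1/10}$
$$b-\lambda-\lambda\log(b/\lambda)=\xi+x^2+o(\Delta).\tag{4.4}$$
The left side is nonnegative and vanishes only at $b=\lambda$.

**If $\xi\ge\Delta/4$**, then $b$ stays on the branch $b>\lambda$, and $b\ge\lambda+\xi/2+x^2$. By (4.1), $\sigma$ turns at a speed comparable to $|\beta|$. Over the sweep,
$$\sum b^{-1/2}=O(L/|\beta|),\qquad\sum b^{-1}=O(|\beta|^{-1}\xi^{-1/2}),\qquad\sum b^{-2}=O(|\beta|^{-1}\xi^{-3/2}).$$
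So the errors in (4.3) add up to $o(\Delta)$, which justifies (4.4). At the next sweep, $\xi$ has decreased by an amount in $[0.9\Delta,1.1\Delta]$.

Over all these sweeps, $\sum b^{-1}=O(\sqrt\eta/\mu)$ and $\sum b^{-2}=O(\mu^{-13/10})$. Thus $y$ moves by $O(\sqrt\eta)$, and (4.2) shows that $\beta$ changes by a factor $1+O(\sqrt\eta)$. The averaged system conserves the energy of the pair and the other semimajor axes, and the errors in the kicks add up to $O(\sqrt\eta\,|\beta|)$. Hence $n-n^0=O(\beta)$. This closes the induction.

**If $\xi=-\Delta/2$**, then (4.4) gives $x^2\ge\Delta/3$, with $x^2$ comparable to $b$ while $b\ge\delta\Delta$. So $x$ stays negative, the errors again add up to $o(\Delta)$, and $b$ decreases to $\delta\Delta$.

From then on we use the true minimal distance $b$, as long as $b\ge r:=m\mu^{-1/4}$. By the two-body approximation of Section 3, a kick changes $b$ by $O(\mu L)$ and changes $x$ by $(1+o(1))Tm\,Zx/b+O(\mu L)$. A drift changes $x$ by $O(\beta)$ and $b$ by $(2+o(1))T\beta x\,\partial_\sigma x$.

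For small $\delta$, it follows that $x\le-\sqrt\Delta/2$, and that $b$ decreases at each period by at least a constant times $\mu^{7/10}\gg r$. This *fall* lasts $O(\mu^{-1/10})$ periods. Its kicks add up to $O(\mu^{1/4})$ and change $\beta$ by $o(\beta)$.

### 4.4. Selection of a continuum

Take a cube of initial conditions in $U$ with the following coordinates:

- a displacement in $[-\tau_0,\tau_0]$ along the secular orbit;
- the ratio $|\beta|\mu^{-2/5}\in[1-\delta_1,1+\delta_1]$, where $\eta\ll\delta_1\ll\tau_0$;
- the numbers $n_k-n_k^0\in[-C\mu^{2/5},C\mu^{2/5}]$ for $k\ne i,j$, with $C$ large.

Let $S=\lfloor\tau_*\mu^{-3/5}/2\pi\rfloor$. Consider the solutions with $\xi\ge\Delta/4$ at all sweeps before the $S$-th, and $\xi\ge-\Delta/2$ at the $S$-th. This set contains one face of the first coordinate and misses the opposite one. Its boundary separates these faces, and on it $\xi=-\Delta/2$ at the $S$-th sweep.

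Let $\ell_k^*$ be the prescribed longitudes. Choose a lift $\ell_i^*$ of the longitude of planet $i$ at the tangency point, corresponding to a possible approach in the $S$-th sweep at time $\tau_*+o(1)$. At the start of the fall, evaluate
$$\Theta_k=\ell_k-\ell_k^*-(n_k^0/n_i^0)(\ell_i-\ell_i^*),$$
with lifts for which it is bounded at $t=0$. It has opposite signs on the two faces of the coordinate $n_k$. Extend it continuously to the cube, preserving these signs.

In a cube, closed sets separating all but one of the pairs of opposite faces have in common a continuum joining the last pair [RSW]. We obtain a continuum of falling solutions with all $\Theta_k=0$. Some of them fall before the approach $\ell_i=\ell_i^*$, and some after.

Among them, keep those with $b\ge r$ at all earlier approaches, and take the component of a late one. It contains a solution with $b=r$ at the preceding approach, and therefore with $b\le-\mu^{3/4}$ at $\ell_i=\ell_i^*$. So on some subcontinuum this last $b$ ranges over $[-\mu^{3/4},\mu^{3/4}]$. There $\ell_k\to\ell_k^*$ and $y=y_*+O(\sqrt\eta)$. Letting $\eta\to0$ slowly proves Theorem 2.4. ∎

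## 5. The diffusion mechanism

Let $U$ have type (S). Call planets $4,\dots,N-1$ *light*. There are at least nine of them, and the other three ellipses cut the plane into four regions. So the inner region contains four light planets, or a middle one contains three, or the outer one contains two. In each case there is a light planet $s$ whose one or two neighbours are light and are not innermost. Until Section 6.3 we set $\nu=0$.

We write $z=z_s$. As long as $z$ crosses neither neighbour, it lies in a compact set $\mathcal K$ of nondegenerate ellipses disjoint from the regions swept by planets $1,2,3$.

### 5.1. The reduced system

Take $n_2^0,n_3^0,n_s^0$ commensurable. For $k=3,s$, put
$$\sigma_k=\frac{\ell_k}{n_k^0}-\frac{\ell_2}{n_2^0},\qquad p_k=\frac1{\sqrt{m_2}}\Big(\frac{n_k}{n_k^0}-\frac{n_2}{n_2^0}\Big),\qquad\varepsilon=\sqrt{\mu/\kappa}.$$
Let $R_{kl}$ be the resonant potentials (B.1). After averaging,
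$$\sigma_k'=p_k/\varepsilon+O(1),\qquad p_k'=-3a_k\,\partial_\sigma R_{k2}/\varepsilon+O(1).$$
These are pendula with energies $\alpha_k=p_k^2/2+3a_kR_{k2}$. Let $(c_k,\psi_k)$ be their action-angle variables in the rotation zone, $c_k$ being the mean of $p_k$ over $\sigma_k$. If $V_k(z_k,z_2)$ is the variance of $3a_kR_{k2}$, their frequencies are
$$\omega_k=\partial_c\alpha_k=c_k-V_k/c_k^3+O(c_k^{-5}).\tag{5.1}$$

Let $\mathbf x$ collect the ellipses, $c_3$ and $c=c_s$. As $\mu\to0$, with $\kappa$ and $M$ fixed,
$$\psi_k'=\omega_k/\varepsilon+O(1),\qquad\mathbf x'=f(\mathbf x,\psi_3,\psi_s)+o(1),\tag{5.2}$$
with $f$ analytic. The only term depending on both angles occurs in $c'$. It comes from the attraction of planet 3 on planets $s$ and $2$, and equals
$$-3M\,\frac{p_s}{\omega_s}\Big(a_s\,\partial_\sigma R_{s3}(\sigma_s-\sigma_3)+a_2\,\partial_\sigma R_{32}(\sigma_3)\Big).\tag{5.3}$$
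It has zero mean, since $p_s/\omega_s=\partial\sigma_s/\partial\psi_s$ and $\partial_\sigma R_{32}$ is proportional to $\partial p_3/\partial\psi_3$. The term proportional to $M$ in $c_3'$ has zero mean for the same reason. For the remaining terms, this is the adiabatic invariance of the actions [AKN, §6.4]. So the mean of (5.2) is
$$c_3'=c'=0,\qquad z'=X_H,\qquad H=\bar R(z,z_1)+\frac{\kappa}{3a_s}\,\alpha_s(c,z,z_2).\tag{5.4}$$
The ellipse $z_3$ obeys the analogous equation. The others obey the secular equations generated by planets 1 and 2. None of them depends on $(z,c)$.

On the resonance $\omega_s=\omega_3$, write the average of (5.3) over $\psi_s-\psi_3=\chi$ as $-M\,\partial_\chi\Pi_1(\chi)$. As $c_3\to\infty$, $\Pi_1$ tends to $3a_sR_{s3}$ up to a constant. By Lemma B.2(a), it is generically nonconstant.

Call $(z,z_2,z_3)$ *good* if there is an interval in which, for all nearby parameters, $\Pi_1$ has exactly one critical point, and this point is an absolute maximum. On a dense open set, the critical points form disjoint analytic branches whose values are identical or strictly ordered. Hence the bad points form a subanalytic set $\mathcal B$ of positive codimension. It does not depend on $E$.

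### 5.2. Planned paths

Fix $c_3$ and a value $c_0$. A *planned path* solves $z'=X_H$ with $c=c_0$, except during finitely many *manoeuvres*.

A manoeuvre starts at a simple zero of $\omega_s-\omega_3$. The path first *sticks*: $c$ varies so as to keep $\omega_s=\omega_3$, until it has changed by a chosen amount $\eta$. Then $c$ stays constant until the next zero, where the path sticks again until $c=c_0$. On each stuck arc we require that $c'\ne0$, and that one interval witnesses goodness throughout.

Let $B$ be a ball of initial ellipses $z$ allowed in $U$.

**Proposition 5.1.** *The other initial data, $c_3$ and $c_0$ can be chosen so that, for every small $\kappa$, some planned path starting in $B$ crosses the ellipse of a neighbour.*

### 5.3. Choice of the parameters

Fix commensurable $n_2^0,n_3^0$. Let $\mathcal Y$ be the open set of pairs $(z_2,z_3)$ at which both partial gradients of $V_3$ are nonzero and Lemma B.2(c) applies. It has full measure. Let $\Sigma$ be the part of the hypersurface $\{\omega_s(c_0)=\omega_3\}$ over $\mathcal Y$ on which the gradients of $\omega_s-\omega_3$ in $z_2$ and in $z_3$ are nonzero.

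We consider countably many choices: $n_s^0$ commensurable with $n_2^0$, $c_3$ a large integer, and $c_0$ in a countable dense set for which $\dim(\mathcal B\cap\Sigma)\le4$. Let $\mathbb T=\gamma_2\times\gamma_3$, with angle variables $(\theta_2,\theta_3)$.

**Lemma 5.2.** *For almost every choice of $E$ and of the remaining data, the following hold for all these choices.*

1. *The vector $(n_k)_{k\ne3,s}$ is Diophantine. No planet has an isochronous family of secular orbits, and the frequencies of the $\gamma_k$, $k\ne s$, are rationally independent.*
2. *Almost every point of $\mathbb T$ is in $\mathcal Y$, and $\partial_{\theta_3}V_3\not\equiv0$ on $\mathbb T$.*
3. *Let $\mathcal Z$ be the set of $z$ for which the covectors $\nabla_zV_s(z,z_2)$, $z_2\in\gamma_2$, annihilate a common nonzero vector. Then $h$ is constant on no arc of $\mathcal Z$.*
4. *For every $h_0$, the set $\mathcal B\cap\Sigma\cap(\{h=h_0\}\times\mathbb T)$ has dimension at most one.*

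*Proof.* Items 1 and 2 follow from Lemmas B.3 and B.2.

For item 3, fix a generic initial $z_2$, and let $\phi(z,z_2)$ be the direction of $\nabla_zV_s$. By Lemma B.2(a), $\phi$ is defined and $\nabla_{z_2}\phi\ne0$, except on countably many points and analytic arcs of $z$. These do not depend on $E$. By Lemma B.2(b), for almost every $E$, $h$ is constant on none of their subarcs.

Elsewhere, let $j(z)$ be the direction and curvature at $z_2$ of the level curve of $\phi(z,\cdot)$. If $z\in\mathcal Z$, then $j(z)$ equals the direction and curvature of $\gamma_2$. By Sard's theorem and Lemma B.2(c), this is a regular value of $j$ for almost every $E$. Its preimages are then isolated.

For item 4, consider the map $\mathbf h=(h(z),h(z_2),h(z_3))$ on a four-dimensional stratum of $\mathcal B\cap\Sigma$. If its rank at a point is less than three, the conormal plane contains a nonzero covector whose three components are multiples of $\nabla h$.

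If this plane projects isomorphically onto both the $z_2$ and the $z_3$ components, we get a fixed relation between the directions of $\nabla h(z_2)$ and $\nabla h(z_3)$. Otherwise one of these projections has rank one. Whether or not the covector lies in its kernel, one of the three directions of $\nabla h$ is then prescribed. By Lemma B.2(b,c), each alternative holds only for a null set of $E$.

So, for almost every $E$, the fibres of $\mathbf h$ are curves outside strata of dimension at most three. On the latter, apply Sard's theorem to $(h(z_2),h(z_3))$. ∎

Choose a regular value $v_0$ of $V_3$ on $\mathbb T$ such that $\partial_{\theta_3}V_3$ takes both signs on $\{V_3=v_0\}$. A generic orbit of the linear flow meets this curve transversally, inside $\mathcal Y$, and in a dense set. Hence it has two consecutive intersections at which **$\partial_{\theta_3}V_3$ takes different values**. Let $\mathcal T$ be a short arc $\{\theta_2=\text{const}\}$ crossing this orbit just before them.

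Put $c=c_3+u/c_3^3$. By (5.1),
$$c_3^3(\omega_s-\omega_3)=u+V_3-V_s+O(c_3^{-2}).\tag{5.5}$$
Take $n_s^0/n_2^0$ with a large denominator, so that $V_s$ is $C^1$-small near $\mathcal K\times\gamma_2$. Take $c_0$ with $u$ close to $-v_0$. Then the two intersections persist as simple zeros $\tau_1<\tau_2$ of (5.5), which lie on $\Sigma$. Moreover, (5.5) changes sign in every time interval of some fixed length $T_0$.

### 5.4. Proof of Proposition 5.1

Fix a large $c_3$, and suppose that the conclusion fails along a sequence $\kappa\to0$.

*The other planets stay in place.* Measure all angles from the pericentre of planet 1. By conservation of angular momentum and secular energy, $e_1$ and $h(z_2)$ vary by $O(\kappa)$. For $k\ne1,2,s$, the derivative of $h(z_k)$ is, to leading order, $\kappa$ times a function with zero mean on each closed orbit. On the time scale $1/\kappa$, any limit of $h(z_k)$ is Lipschitz. Its derivative vanishes except on the countably many levels resonant with $\gamma_2$, so it is constant. Thus these planets remain $o(1)$-close to their $\gamma_k$ for a time $T_\kappa/\kappa$, for some $T_\kappa\to\infty$.

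*Growth of area.* During this time, $(\theta_2,\theta_3)$ crosses $\mathcal T$ at points $\vartheta_1,\dots,\vartheta_K$, with $\kappa K\to\infty$. Let $A_l$ be the set of positions $z$ at the $l$-th crossing of the planned paths that manoeuvre only at the zeros $\tau_1,\tau_2$. The areas $|A_l|$ are nondecreasing, bounded, and at least $|B|$.

Suppose that (5.5) is positive between $\tau_1$ and $\tau_2$; the other case is symmetric. A manoeuvre is then the flow of the $C^{1,1}$ Hamiltonian
$$H|_{c=c_0}-\frac\kappa{3a_s}\int_{c_0-\eta}^{c_0}(\omega_s(c)-\omega_3)_+\,dc .$$
Relative to free motion, it is therefore an area preserving map $\mathrm{id}+\kappa X_{\Phi_\eta}+o(\kappa)$, where
$$\Phi_\eta(z,\vartheta)=-\frac1{3a_s}\int_{c_0-\eta}^{c_0}\int_{\tau_1(c)}^{\tau_2(c)}(\omega_s(c)-\omega_3)\,d\tau\,dc$$
is computed along the secular flow. For a smooth function $0\le\varphi\le1$ supported where the manoeuvre is allowed, we obtain
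$$|A_{l+1}|-|A_l|\ge\kappa\int_{A_l}X_{\Phi_\eta}\varphi(\cdot,\vartheta_l)+o(\kappa).\tag{5.6}$$

Take a weak limit of $K^{-1}\sum_l\mathbf 1_{A_l}dz\otimes\delta_{\vartheta_l}$. The total growth of area is bounded, so the limit is invariant under the secular return map. By unique ergodicity on $\mathbb T$, it has a density $\rho\le1$ with respect to area times normalized length. By Lemma 5.2(1), almost every torus $\gamma\times\mathbb T$ is ergodic. So $\rho=\rho(z)$ is invariant under $X_h$. It is supported in $\mathcal K$, and $\int\rho\ge|B|$.

Summing (5.6) and dividing by $\kappa K$ gives, in the sense of distributions,
$$X_{\Phi_\eta}\rho\ge0\quad\text{wherever the manoeuvre is allowed.}\tag{5.7}$$

*A common invariant curve.* In the $F$-plane, take the union of the discs bounded by closed orbits in $\operatorname{supp}\rho$, and then the interior of its closure. Its area is at least $|B|$, and each component contains a critical point of $h$. So some component has diameter bounded below independently of $c_3$.

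The outer boundary $\mathcal C$ of this component is an invariant subset of $\operatorname{supp}\rho$. It is a closed orbit or lies in a critical level, so it is a finite union of analytic arcs in one level of $h$. Just outside each arc $\rho$ vanishes, since closed orbits of the support accumulating from outside would make the arc interior.

We claim that every $\Phi_\eta(\cdot,\vartheta)$ is constant on $\mathcal C$. Otherwise, take the first Taylor coefficient in $\eta$ that is not. Its Hamiltonian field has zero flux through $\mathcal C$, so it points outwards on an open subset of $\mathcal C\times\mathcal T$. By Lemma 5.2(4), this subset contains a point for which both zeros are good. Manoeuvres with small $\eta$ are allowed there. Then (5.7) forces $\rho$ to vanish on the inner side too, which contradicts $\mathcal C\subset\operatorname{supp}\rho$.

*There is no such curve.* Suppose that this happens for arbitrarily large $c_3$. The curves $\mathcal C$ accumulate on a nontrivial continuum in a level of $h$. Let $\xi$ be a limit of their unit tangent vectors, and let $\xi(\tau)$ be its image under the linearized flow. By (5.5),
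$$\Gamma(\tau_1)=\Gamma(\tau_2),\qquad\text{where}\quad\Gamma(\tau)=\int_0^\tau\nabla_zV_s(z(t),z_2(t))\,\xi(t)\,dt,$$
for an open set of $(u,\theta_3)$.

The analytic function $\Gamma$ does not depend on $(u,\theta_3)$. The Jacobian of $(u,\theta_3)\mapsto(\tau_1,\tau_2)$ is a nonzero multiple of $\partial_{\theta_3}V_3(\tau_1)-\partial_{\theta_3}V_3(\tau_2)$, which is not zero. So $\tau_1$ and $\tau_2$ vary independently, and $\Gamma$ is constant.

The set of limit tangent directions is invariant under the flow. Hence each of them is annihilated by $\nabla_zV_s(z,z_2)$ for all $z_2\in\gamma_2$. The continuum thus lies in the analytic set $\mathcal Z$, against Lemma 5.2(3). ∎

## 6. Shadowing of planned paths

Fix $\kappa$ small, and take the path of Proposition 5.1. The crossing survives small changes of the initial point, of $c_0$ and of the sizes of the manoeuvres. We may therefore assume two generic properties.

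First, $\Pi_1$ is nonconstant whenever $\omega_s=\omega_3$. Second, on the free arcs, all critical values of $r=\omega_s/\omega_3$ satisfy $|r-l/k|\ge\gamma k^{-3}$ for some $\gamma>0$. The latter holds for almost all parameters because, on short time intervals, $r$ increases with $c$ at a definite rate.

**Proposition 6.1.** *For $M$ large and outside a countable set, this path is a limit, as $\mu\to0$, of solutions starting in $U$.*

### 6.1. Free arcs

For a resonance $r=l/k$, put $\chi=k\psi_s-l\psi_3$ and $P=k\omega_s-l\omega_3$. Averaging (5.2) over the remaining fast angle gives
$$\varepsilon\chi'=P+O(\varepsilon),\qquad P'=-\partial_\chi\Pi(\mathbf x,\chi)+O(P)+o(1),\qquad\Pi=-D\chi+M\,\widetilde\Pi .\tag{6.1}$$
Here $D$ is the derivative of $P$ along (5.4), and $\widetilde\Pi$ is periodic and of size $O(e^{-k/C})$. For $r=1$, $\widetilde\Pi$ is a positive multiple of $\Pi_1$.

Call a crossing of a resonance *capturing* if $\partial_\chi\Pi$ changes sign. By the Diophantine condition, $\partial_\chi\Pi$ has zeros at only finitely many crossings. For $M$ outside a countable set, all of these are capturing. For large $M$, every crossing of $r=1$ is capturing. So capturing crossings are at most $T_0$ apart.

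A *limit path* is a uniform limit of $\mathbf x(\tau)$ as $\mu\to0$. It is Lipschitz, and all its components except $c$ obey the averaged equations. Almost everywhere, $c'=0$ unless $r=l/k$ and $r'=0$. In that case $\partial_\chi\Pi$ must have a zero, and $|c'|\le Ce^{-k/C}$.

**Lemma 6.2.** *Between capturing crossings, a limit path that starts $\delta$-close to a free arc stays $O(\delta)$-close to it, and its $c$ changes by $o(\delta)$.*

*Proof.* Let $r_0$ be the ratio on the planned arc. Suppose that a path $C\delta$-close to it sticks at $l/k$. Then
$$|r_0-l/k|=O(\delta),\qquad|r_0'|=O(\delta+e^{-k/C}).$$
For small $\delta$, bounded values of $k$ are excluded. So we are near a critical point of $r_0$, with critical value $r_*$, and $|r_0-r_*|=O(|r_0'|)$. The Diophantine condition gives $k^{-3}=O(\delta)$. Thus $c'$ is smaller than any power of $\delta$, and Gronwall's inequality concludes. ∎

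### 6.2. Capturing crossings

We prove by induction the following property of each capturing crossing.

> $(*)$ For every $\delta>0$, there are continua of solutions from $U$ whose limit paths stay $\delta$-close to the planned path until they meet this resonance, and two of which meet it with different values of $\Psi=\lim\varepsilon\chi=\int P\,d\tau$.

Assume $(*)$, and assume by symmetry that $D>0$. In the time $\tau/\sqrt\varepsilon$, (6.1) converges to the frozen equation $\ddot\chi=-\partial_\chi\Pi$. Solutions arrive from $\chi=+\infty$, turn, and leave again.

*A segment of energies.* Choose a section $\chi=\chi_1$ between the two turning points given by $(*)$. One solution crosses it with $\dot\chi\to-\infty$, and the other does not reach it. Consider the solutions that reach it with $\dot\chi\le-1$ throughout the approach, and take the component of the first one. It contains a solution with $\dot\chi=-1$ at some moment. By the frozen energy, this solution has bounded speed at the section. Letting $\delta\to0$ slowly, we obtain continua that converge to the planned path and cover any prescribed compact interval of sufficiently high frozen energies.

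*Sticking.* Since the crossing is capturing, $\Pi$ has a strict local maximum $\chi_*$ higher than all values to its right. Its translates to the left have arbitrarily high energy. Choose an interval $I$ around one of them such that, along a short stuck arc:

1. the force points outwards at both ends of $I$;
2. a frozen solution that stays in $I$ for all negative times and leaves on the right tends to $+\infty$.

On a stuck arc of a manoeuvre, the interval given by goodness has these properties along the whole arc when $M$ is large. Indeed, the critical points of $\Pi$ in $I$ lie to the left of the absolute maximum of $\Pi_1$. A solution as in 2 passes over this maximum, and beyond it $\Pi$ is strictly lower.

Solutions with energy slightly above $\Pi(\chi_*)$ leave $I$ on the left. Those slightly below leave on the right. By 1, exits are transversal, so both events are open. Hence some solution remains in $I$ along the whole arc. Its limit has $P\equiv0$, so it is the stuck path. By connectedness, a subcontinuum leaves on the right at all times of any chosen subinterval.

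By 2, these solutions then acquire large positive speed. From there $\dot\chi^2$ increases at every turn, because $D>0$. So their limit paths leave the resonance at the exit time.

*The next crossing.* We have obtained limit paths with a common past, released with all values of $c$ in a small interval containing the planned value. If the plan is to cross without sticking, that value is an endpoint. Take two values differing by $\delta$. At the next capturing crossing, after a time $T\le T_0$, Lemma 6.2 shows that the values of $\Psi$ differ by
$$k\delta\int_0^T\big(\partial_c\omega_s+O(\kappa)\big)\,d\tau+o(\delta).$$
This is not zero, since $\partial_c\omega_s\ge1/2$ and $\kappa$ is small. So $(*)$ holds there.

The induction starts in the same way, by varying $c$ at $\tau=0$. This proves Proposition 6.1. ∎

### 6.3. Completion of the proof of Theorem 2.5

Choose a time $\tau_*$ on a free arc at which $z$ crosses the ellipse of a neighbour $k$, $r$ is irrational, and all eccentricities lie in $(0,1)$. Place both planets at a crossing point. Since $n_k/n_s$ is irrational, their Keplerian motions collide at most twice. We take the first collision as our collision state.

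As $\mu\to0$, the longitudes of all planets other than $k$ become dense during any time interval around $\tau_*$. So there are times $t$, with $\mu t\to\tau_*$, at which they converge to the prescribed values.

Place planet $k$ at $q_s(t)$, with semimajor axis $a_k^0$ and velocity converging to the required one. Rotate $w$ through an arc of length $\mu^{2/3}$. This changes $n_k$ by an amount comparable to $\mu^{2/3}$. Backwards in time, all these solutions follow the secular orbit of planet $k$, and their initial longitudes cover the circle. So one of them starts in $U$.

We need this collision to be the first one of the pair. In the symplectic space of orbits of planet $k$, a collision with planet $s$ defines an analytic hypersurface. On it, the Poincaré–Cartan form is $-\frac12|w|^2dt$ up to an exact form. Its characteristics are therefore the circles on which $t$ and $|w|$ are constant.

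If an earlier collision occurred on an open part of our hypersurface, the two hypersurfaces would share their characteristics. By analyticity, $q_k(t_1)=q_s(t_1)$ would hold at a fixed time $t_1<t$ along a whole arc as above. Comparing the longitudes at the two ends of the arc gives
$$(t-t_1)\mu^{2/3}=O\big(\mu^{2/3}+\mu(t-t_1)\big).$$
So $t-t_1$ is bounded, and the limiting Keplerian motion has an earlier collision. This contradicts our choice.

Hence, after an arbitrarily small perturbation, the collision is the first one. Perturbing the other massless planets removes their collisions too. On a short arc of initial conditions transversal to the hypersurface, $b$ takes both signs. For fixed $\mu$, this persists for small $\nu>0$, with $|b|/m_i$ arbitrarily large at the ends of the arc. So $U$ reaches the collision state. ∎

## Appendix A. The escape criterion

We prove Proposition 2.2 with a variant of Graf's convex function [Gr] that is uniform in the masses.

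For a set $S$ of bodies, let $m_S$ be its mass and $x_S$ its centre of mass. Let $0=s_0<\dots<s_p$, with $p<2^N$, be the values of $m_S$. Let $\beta$ be the piecewise linear function with $\beta(0)=0$ and slope $p-l$ on $[s_l,s_{l+1}]$. Put
$$\varrho(t)=2^{-N-2}\delta\,(R+vt),\qquad X=\max_{S\ne\emptyset}\Big(x_S-\varrho\,\frac{\beta(m_S)}{m_S}\Big).$$
Then $\max x_k-2^N\varrho\le X\le\max x_k$.

A maximizing set $S$ also maximizes $\sum_{k\in S}m_k(x_k-X)-\varrho\beta(m_S)$ among all sets, including the empty one. Removing $k\in S$, or adding $l\notin S$, gives
$$x_k-X\ge\varrho\,\beta'_-(m_S),\qquad x_l-X\le\varrho\,\beta'_+(m_S).$$
Hence $x_k-x_l\ge\varrho$, and $\ddot x_S\ge-2/\varrho^2$. Since $\varrho$ is affine, $\ddot X\ge-2/\varrho^2$ in the sense of distributions.

At $t=0$, we have $X\ge(1-\delta/4)R$, so $S=\{j\}$ and $\dot X\ge3v/4$. By hypothesis, $\int_0^\infty2\varrho^{-2}dt\le v/4$. Therefore $X\ge3R/4+vt/2$. ∎

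## Appendix B. The averaged potentials

For nested ellipses with common period $T$, define
$$R(\sigma;z,z')=\frac1T\int_0^T\Big(\frac1{|q(t+\sigma)-q'(t)|}-\dot q(t+\sigma)\cdot\dot q'(t)\Big)dt,\tag{B.1}$$
where $q,q'$ are the Keplerian motions on $z,z'$. Its mean in $\sigma$ is $\bar R$. Let $V$ be its variance. These functions are analytic, even when the inner ellipse is degenerate.

**Lemma B.1.** *Near a tangent pair whose outer ellipse is nondegenerate, and after multiplying $g$ by a positive analytic function,*
$$\bar R=B_0-A_0\sqrt g,\qquad R=B_1-A_1\log(g+x^2).$$
*The second formula holds near a collision value of $\sigma$. The coefficients are analytic, with $A_0,A_1>0$. The function $x$ is a coordinate replacing $\sigma$, and $b=g+x^2$ is the signed minimal distance. In particular, where $\nabla g\ne0$, the gradients of $\bar R$ and $V$ blow up as $g\to0$, and their directions tend to that of $\nabla g$.*

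*Proof.* The relative velocity at the contact point is nonzero. By the Morse lemma, $|q-q'|^2=b^2+\tilde t^{\,2}$ in a suitable local time $\tilde t$. Integration gives the logarithm. The contact is quadratic, so $b$ has a nondegenerate critical point in $\sigma$, and $b=g+x^2$.

Integration in $x$ gives the formula for $\bar R$. This computation is local on the torus of longitudes and does not need commensurability. It also shows that $-\partial_gV$ is comparable to $|\log g|/\sqrt g$, while the derivatives of $V$ at fixed $g$ are bounded. ∎

**Lemma B.2.** *The following hold for nested nondegenerate ellipses, with $E$ ranging over its three parameters.*

- **(a)** *For fixed distinct commensurable periods and almost every $(z,z')$, $R$ is nonconstant, $\nabla_zV\ne0$, and the direction of $\nabla_zV$ has nonzero gradient in $z'$.*
- **(b)** *For every $z$, the direction of $\nabla h(z)$ takes a given value only on a null set of $E$.*
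- **(c)** *For almost every $z$, the map from $E$ to the direction and curvature of the level curve of $h$ at $z$ is a submersion almost everywhere. For almost every $(z,z')$, so is the map from $E$ to the directions of $\nabla h(z)$ and $\nabla h(z')$.*

*Proof.* In the variables $(a,F)$, the nested configurations with a given order form a convex set. By analyticity, it suffices to verify each nonvanishing condition somewhere.

Near a tangency, $R$ is unbounded, and the gradients in (a) and (b) become parallel to $F-F'$. This vector turns when $F'$ moves on $\{g=0\}$. This proves (a) and (b).

Near circular orbits, the Laplace–Lagrange expansion [MD, Ch. 7] reads
$$h=h_0(E)+A\,|F-\vartheta F_1|^2+O_4,\qquad A,\vartheta>0.$$
So the level curves are close to circles centred at $\vartheta F_1$. Varying $F_1$ near $0$, with $F$ and $F'$ not parallel, gives (c). ∎

**Lemma B.3.** *Fix $a$ and $a_1\ne a,2a$. For all but countably many $e_1$, no family of closed orbits of $X_h$ has constant period.*

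*Proof.* Otherwise, by analyticity, there is such a family for an interval of $e_1$. A closed orbit bounds an invariant disc, on which the flow is then periodic. So the disc contains a nondegenerate centre. The maximal domain $\mathcal D$ of periodic motion around it is the whole sphere or accumulates on $\{g=0\}$.

Continue this centre to smaller $e_1$. It remains isochronous as long as it is nondegenerate. We claim that the continuation reaches $e_1=0$.

By Lemma B.1, $h$ has no critical points near $\{g=0\}$, except where $\nabla g=0$. This happens only at a degenerate ellipse on the axis of $E$, when $2a=a_1(1\pm e_1)$. There $g$ has a nondegenerate critical point, and $B_0$ is critical by symmetry. So this ellipse is the only possible critical point of $h$ nearby. For the sign $+$, it is a saddle. For the sign $-$, it is not nested for slightly larger $e_1$. Hence the centre stays away from $\{g=0\}$.

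Suppose that its frequency tends to zero. Then so does the oscillation of $h$ on $\mathcal D$, which is the frequency times the area divided by $2\pi$. The limit of $\mathcal D$ is then a continuum of critical points. It cannot reach $\{g=0\}$, so it is the whole sphere. But $h$ is not constant on the sphere: its average over rotations is the time average of an increasing convex function of $|q|$, and the mean of $|q|$ is $a(1+e^2/2)$. This proves the claim.

At $e_1=0$, $h$ depends only on the angular momentum, and isochronicity makes it affine. If $\{g=0\}$ is not empty, this contradicts Lemma B.1. If it is empty, it contradicts the fact that $h$ is even and nonconstant. ∎
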